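\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Quad}{\mathbb{R}_+^2}
\title{Lamplighter-like geometry over arbitrary base groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We strengthen the Embedding Theorem of Genevois and Tessera for halo products, and we remove its hypotheses altogether for quasi-isometries between wreath products, lampjugglers, lampdesigners and lampcloners. Every such quasi-isometry coarsely preserves the projection to the base, and it is aptolic if the base is one-ended. Consequently, the infinite base of a wreath product of non-trivial finitely generated groups is a quasi-isometry invariant. We also complete the classification of lamplighter groups up to quasi-isometry.
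\end{abstract}

\tableofcontents

\section{Introduction}

Given two groups $F$ and $H$, the semidirect product
$$F \wr H := \Big( \bigoplus_H F \Big) \rtimes H$$
is the \emph{wreath product} with \emph{lamp group} $F$ and \emph{base} $H$. It is a \emph{lamplighter group} when $F$ is finite and non-trivial. The study of these groups up to quasi-isometry goes back to Dyubina \cite{Dyu}. Lamplighters were classified by Eskin, Fisher and Whyte over two-ended groups \cite{EFW1,EFW2}, and by Genevois and Tessera over one-ended finitely presented groups \cite{GT21}.

In \cite{GT24}, Genevois and Tessera placed wreath products in the larger family of \emph{halo products} $\mathscr{L}H=L(H)\rtimes H$, in which every element of $L(H)$ has a finite support in $H$ (see Section~\ref{s:halo}). A point of $\mathscr{L}H$ is a pair $(c,p)$, made of a \emph{colouring} $c\in L(H)$ and an \emph{arrow} $p\in H$. We write $\pi(c,p)=p$. The preimages of points under $\pi$ are the \emph{fibres}, the sets $\{c\}\times H$ are the \emph{leaves}, and a \emph{pseudo-leaf of width $R$} is a set
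$$\big\{(c,p) \mid \supp(c_0^{-1}c)\subset \{p_0,p\}^{+R}\big\},$$
where $S^{+R}$ denotes the $R$-neighbourhood of $S$. Their main result, the Embedding Theorem \cite[Theorems~1.2 and~4.2]{GT24}, is that a coarse embedding $Z\to\mathscr{L}H$ takes its values in a pseudo-leaf, provided that $L(H)$ is locally finite and that $Z$ has the \emph{thick bigon property}. Applied to leaves, it is the starting point of all their classification results.

Both hypotheses are restrictive. The first excludes infinite lamp groups, and the second fails for free groups and for lamplighters themselves. Bensaid, Genevois and Tessera \cite{BGT} and Dumoncel \cite{Dum25} have since treated infinite lamp groups, under conditions on the subsets that coarsely separate the base. We refer to \cite{Dum26} for a recent account of the subject. The goal of this article is to dispense with such conditions.

\paragraph{The Embedding Theorem.} We first weaken the hypotheses for arbitrary halo products. The terminology is defined in Section~\ref{s:embedding}.

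\begin{thm}\label{t:embedding}
Let $\mathscr{L}H$ be a finitely generated halo product. Let $Z$ be a geodesic space that is not separated by any family of subsets embedding uniformly coarsely into $L(H)$. Then the image of every coarse embedding $\rho:Z\to\mathscr{L}H$ lies in a pseudo-leaf, whose width depends only on $Z$, $\mathscr{L}H$ and the parameters of $\rho$.

If $L(H)$ is locally finite, it suffices that $Z$ is not separated by any zero-dimensional family. This condition is strictly weaker than the thick bigon property.
\end{thm}

The proof is short and involves no coarse homotopy in the target. However, no statement with this conclusion can apply when $Z$ is itself a lamplighter, as the identity map shows. Our central result is an embedding theorem for precisely such spaces.

We call a halo product \emph{standard} if its base is infinite and finitely generated, and if it is a wreath product with a non-trivial finitely generated lamp group (finite or not), a lampjuggler, a lampdesigner with a finite lamp group, or a lampcloner over a finite field. Lamplighters over two-ended groups are called \emph{exceptional}.

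\begin{thm}\label{t:alternative}
Let $\Phi:\mathscr{M}H\to\mathscr{N}K$ be a quasi-isometric embedding between standard halo products, with $\mathscr{M}H$ not exceptional. One of the following holds.
\begin{itemize}
\item[(i)] The image of $\Phi$ lies in a neighbourhood of a leaf.
\item[(ii)] For every $\epsilon>0$ there is $D\geq 0$ such that $d(\pi\Phi(x),\pi\Phi(x'))\leq \epsilon\, d(x,x')+D$ whenever $x$ and $x'$ lie in a common fibre.
\end{itemize}
\end{thm}

\paragraph{Rigidity of quasi-isometries.} For quasi-isometries, the first case is impossible and the error in the second case can be made bounded. Following \cite{GT24}, a quasi-isometry is \emph{aptolic} if it has the form $(c,p)\mapsto(\alpha(c),\beta(p))$, with $\alpha$ a bijection and $\beta$ a quasi-isometry.

\begin{thm}\label{t:rigidity}
Let $\Phi:\mathscr{M}H\to\mathscr{N}K$ be a quasi-isometry between standard halo products. There is a quasi-isometry $\beta:H\to K$ such that $\pi\circ\Phi$ lies at finite distance from $\beta\circ\pi$. If $H$ is one-ended, then $\Phi$ lies at finite distance from an aptolic quasi-isometry.
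\end{thm}

When both groups are exceptional, this is the theorem of Eskin, Fisher and Whyte, which we quote and do not reprove. One-endedness is optimal in the second assertion, since lamplighters over multi-ended groups have non-aptolic quasi-isometries \cite{GT21}. Some restriction on the halos is also necessary; see Example~\ref{e:iterated}.

\begin{cor}\label{c:wreath}
Let $E,F,H,K$ be finitely generated groups, with $E,F$ non-trivial and $H,K$ infinite. If $E\wr H$ and $F\wr K$ are quasi-isometric, then so are $H$ and $K$, and each of $E,F$ embeds quasi-isometrically into a finite power of the other.
\end{cor}

This was known for finite lamp groups and finitely presented bases \cite{GT21}, for finite lamp groups and bases with the thick bigon property \cite{GT24}, and under non-embedding and non-separation assumptions on the bases \cite{BGT}.

\paragraph{Classification.} A quasi-isometry $\beta:H\to K$ is \emph{quasi-$\kappa$-to-one} \cite{GT22} if there is a constant $C$ such that $\big||\beta^{-1}(T)|-\kappa|T|\big|\leq C|\partial T|$ for every finite $T\subset K$, where $\partial T=T^{+1}\setminus T$. The next theorem gives a complete answer to \cite[Question~1.1]{GT21}.

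\begin{thm}\label{t:lamplighters}
Let $E,F$ be non-trivial finite groups and $H,K$ infinite finitely generated groups.
\begin{itemize}
\item If $H$ is amenable, then $E\wr H$ and $F\wr K$ are quasi-isometric if and only if $|E|=k^m$ and $|F|=k^n$ for some integers $k,m,n$ such that there is a quasi-$(n/m)$-to-one quasi-isometry $H\to K$.
\item If $H$ is not amenable, then $E\wr H$ and $F\wr K$ are quasi-isometric if and only if $H,K$ are quasi-isometric and $|E|,|F|$ have the same prime divisors.
\end{itemize}
\end{thm}

For instance, $\Z/2\Z\wr\mathbb{F}_2$ and $\Z/3\Z\wr\mathbb{F}_2$ are not quasi-isometric, where $\mathbb{F}_2$ is the free group of rank two. We also remove the assumptions on the bases from \cite[Theorem~8.7]{GT24} and from the corresponding theorem of \cite{Dum25}. Here $\circledS_mH$ denotes the lampjuggler $\mathrm{FSym}(H\times\{1,\dots,m\})\rtimes H$.

\begin{thm}\label{t:scaling}
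Let $H,K$ be infinite finitely generated groups and $m,n\geq1$. The following are equivalent: $\circledS_mH$ and $\circledS_nK$ are quasi-isometric; $\Z^m\wr H$ and $\Z^n\wr K$ are quasi-isometric; there is a quasi-$(n/m)$-to-one quasi-isometry $H\to K$.
\end{thm}

\paragraph{About the proofs.} Earlier work starts by recognising the leaves, which requires some knowledge of the base. We recognise the fibres instead. At scale $r$, the lamps lying at distance $o(r)$ from the arrow already span a biLipschitz quadrant. Plane topology shows that, in an asymptotic cone, the image of this quadrant is either \emph{vertical} (the arrow does not move) or \emph{horizontal} (only the arrow moves). Because distant lamps commute, each quadrant has many parallel copies, and this forces all the quadrants to be of the same type. The two types give the two cases of Theorem~\ref{t:alternative}.

Locating flat pieces of asymptotic cones by topological means is a classical strategy \cite{KL,DS}. The separation hypothesis of Theorem~\ref{t:embedding} is modelled on \cite{BGT}, and the argument on squares in Section~\ref{s:one} comes from \cite{GT21,GT24}.

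\paragraph{Organisation of the article.} Section~\ref{s:halo} collects the properties of standard halo products that we need. Theorems~\ref{t:embedding}, \ref{t:alternative} and~\ref{t:rigidity} are proved in Sections~\ref{s:embedding}, \ref{s:cones} and~\ref{s:rigidity} respectively. Section~\ref{s:class} contains the applications, and Section~\ref{s:final} discusses what remains open.

\section{Standard halo products}\label{s:halo}

Recall from \cite{GT24} that a \emph{halo} over a group $H$ consists of a group $L(H)$ and of subgroups $L(S)$, $S\subset H$, such that $L(\emptyset)=\{1\}$, such that $L(R)\cap L(S)=L(R\cap S)$, and such that the $L(S)$ with $S$ finite generate $L(H)$. If $H$ acts on $L(H)$ with $h\cdot L(S)=L(hS)$, the \emph{halo product} is $\mathscr{L}H=L(H)\rtimes H$. The \emph{support} of $c\in L(H)$ is the smallest $S$ with $c\in L(S)$. Two colourings $c,c'$ \emph{agree at} $y\in H$ if $y\notin\supp(c^{-1}c')$. This is an equivalence relation.

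Finitely generated groups are identified with their Cayley graphs, and $|\cdot|$ denotes word length. We generate $\mathscr{L}H$ by a finite generating set of $H$ together with a finite symmetric subset of $L(B(1,r_0))$, for some $r_0$. A \emph{step} from $(c,p)$ either moves the arrow to a neighbour, or multiplies $c$ on the right by a \emph{letter}, that is, by the conjugate under $p$ of a generator lying in $L(H)$. Hence:

\begin{fact}\label{f:local}
If $(c,p)$ and $(c',p')$ are at distance $d\geq1$, then $\supp(c^{-1}c')\subset B(p,d-1+r_0)$.
\end{fact}

The standard halos are the following, where $H$ is infinite and finitely generated.
\begin{itemize}
\item \emph{Wreath products}: $L(S)=\bigoplus_SF$, with $F$ non-trivial and finitely generated.
\item \emph{Lampjugglers}: $L(S)=\mathrm{FSym}(S\times I)$, with $I=\{1,\dots,n\}$.
\item \emph{Lampdesigners}: $L(S)=(\bigoplus_SF)\rtimes\mathrm{FSym}(S)$ with $F$ finite, acting on $S\times I$ for $I=F$.
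\item \emph{Lampcloners}: $L(S)$ is the group of invertible $H\times H$ matrices over a finite field $\mathfrak{k}$ that differ from the identity in finitely many entries, all indexed by $S\times S$.
\end{itemize}
For wreath products, the letters are the generators of $F$ placed at the arrow. In the three other families, they are the non-trivial elements of the groups $L(e)$, where $e$ is an edge containing the arrow. We say that the letter is \emph{carried} by this vertex or edge, and we take $r_0=1$.

In all cases, colourings with disjoint supports commute. If $S$ is connected and $|S|\geq2$, then $L(S)$ is generated by the letters carried by $S$, so that $cL(S)\times S$ is connected.

Outside the case of wreath products, $L(S)$ is finite when $S$ is finite, and each $L(\{p,p'\})$ contains the \emph{swap} of $p$ and $p'$. Moreover $L(H)$ acts on a vector space $W=\bigoplus_HV$, where $V$ is $\mathfrak{k}$ or a space with basis $I$. Writing $W_S=\bigoplus_SV$, the group $L(S)$ preserves $W_S$ and fixes $W_{H\setminus S}$ pointwise.

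In the rest of this section, $\mathscr{L}H$ is standard. Our first lemma is a form of the fullness property of \cite{GT24}.

\begin{lemma}\label{l:split}
Let $R,S,T\subset H$ be finite and pairwise disjoint. If $a\in L(R\cup S)$, $b\in L(S\cup T)$ and $ab\in L(R\cup T)$, then $a\in L(R)L(S)$.
\end{lemma}

\begin{proof}
This is clear for wreath products. Otherwise, we have $aW_R=abW_R\subset W_{R\cup S}\cap W_{R\cup T}=W_R$, and $a^{-1}W_S=a^{-1}(ab)W_S=bW_S\subset W_S$. So $a$ is block diagonal, and in each family its two blocks belong to $L(R)$ and $L(S)$.
\end{proof}

\begin{lemma}\label{l:compress}
Let $J\subset O\subset\Omega\subset H$ with $J$ finite, set $\Omega_0=(\Omega\setminus O)\cup J$, and let $P\subset\Omega_0$ be finite. If $k_1,\dots,k_m\in L(\Omega)$ and $|J|\geq2m|P|$, then there is $w\in L(O)$ such that $wk_i\in L(\Omega_0)L(\Omega\setminus P)$ for every $i$.
\end{lemma}

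\begin{proof}
We may assume that $\Omega$ is finite. For wreath products, take $w=1$. For lampjugglers and lampdesigners, choose $w\in L(O)$ sending all the sets $k_i(P\times I)\cap(O\times I)$ into $J\times I$. Then some $\kappa_i\in L(\Omega_0)$ coincides with $wk_i$ on $P\times I$, and $\kappa_i^{-1}wk_i\in L(\Omega\setminus P)$.

For lampcloners, consider the vectors $k_ie_p$ and the linear forms $e_p^*k_i^{-1}$, where $p\in P$ and $(e_p)$ is the canonical basis. There are at most $|J|/2$ of each. So we can write $W_O=W_1\oplus W_2$, where $W_1$ has dimension $|J|$ and contains the $W_O$-components of the vectors, and where the forms vanish on $W_2$. Let $w\in L(O)$ send $W_1$ to $W_J$ and $W_2$ to $W_{O\setminus J}$. For each $i$, the vectors $wk_ie_p$ and the forms $e_p^*(wk_i)^{-1}$ make up a biorthogonal system supported in $\Omega_0$. It is the image of $(e_p,e_p^*)_{p\in P}$ under some $\kappa_i\in L(\Omega_0)$. Again $\kappa_i^{-1}wk_i\in L(\Omega\setminus P)$.
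\end{proof}

The next estimate says that an operation performed far away, however long it is, does not help to build a colouring supported near the origin.

\begin{prop}\label{p:screen}
There are a constant $C_0$ and a non-decreasing function $\tau$ with the following property. Let $\eta\geq1$ be an integer and $a,b\in L(H)$, and set $\ell=|a|+|b|$. If $u=avb$ with $u\in L(B(1,\eta))$ and $v\in L(H\setminus B(1,2\eta))$, then
$$|u|\leq C_0\ell+\tau(\ell/\eta).$$
\end{prop}

\begin{proof}
Geodesic words write $a$ and $b$ as products of at most $\ell$ letters in total. In a wreath product, erasing the letters carried outside $B(1,\eta)$ gives $|u|\leq\ell$. We turn to the other families.

An edge leaves at most one of the balls $B(1,t)$. So, for some $t\in[\eta,2\eta-1]$, the number $m$ of letters whose edge joins $D=B(1,t)$ to $O=H\setminus D$ is at most $\ell/\eta$. Since $L(D)$ and $L(O)$ commute and $v\in L(O)$, we get
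$$u=g_0k_0\,\sigma_1\,g_1k_1\cdots\sigma_m\,g_mk_m,$$
where $g_i\in L(D)$, $k_i\in L(O)$, and $\sigma_i\in L(\{n_i,o_i\})$ with $n_i\in D$ and $o_i\in O$. Each $g_i$ is obtained by going to the beginning of the corresponding part of the words, following it while skipping the letters carried by $O$, and returning to $1$. Hence $\sum|g_i|\leq\ell+4m\eta\leq5\ell$. If $m=0$, then $k_0\in L(D)\cap L(O)=\{1\}$ and we are done.

Otherwise, let $J\subset O$ consist of $2m$ consecutive vertices of a geodesic ray issued from $1$, starting with the vertex $j$ of length $t+1$. Conjugating $\sigma_i$ by the swap of $o_i$ and $j$, and absorbing this swap into $k_{i-1}$ and $k_i$, we may assume that $\sigma_i\in L(\{n_i,j\})$. Using swaps along a path from $j$ to $n_i$, we see that $|\sigma_i|=O(\eta)$. With $h_i=k_0\cdots k_{i-1}$,
$$u=g_0\,(h_1\sigma_1h_1^{-1})\,g_1\cdots(h_m\sigma_mh_m^{-1})\,g_m\,h_{m+1}.$$
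Apply Lemma~\ref{l:compress} with $\Omega=O$ and $P=\{j\}$. We find $w\in L(O)$ and $\kappa_i\in L(J)$ such that $wh_i\in\kappa_iL(O\setminus\{j\})$ for $1\leq i\leq m$. Now $w$ commutes with $u$ and with the $g_i$, and $L(O\setminus\{j\})$ commutes with the $\sigma_i$. Conjugating by $w$ therefore gives
$$u=g_0\,(\kappa_1\sigma_1\kappa_1^{-1})\,g_1\cdots(\kappa_m\sigma_m\kappa_m^{-1})\,g_m\,\kappa,$$
where $\kappa=wh_{m+1}w^{-1}$ lies in $L(O)\cap L(D\cup J)=L(J)$. An element of $L(J)$ has length at most $4\eta+\tau_0(m)$, where $\tau_0(m)$ is the diameter of the finite group $L(B(1,2m))$. Thus $|u|\leq5\ell+O(m\eta)+(2m+1)\tau_0(m)$, and $m\eta\leq\ell$.
\end{proof}

Finally, we construct the quadrants. This is the only place where exceptional groups have to be set aside.

\begin{lemma}\label{l:quadrant}
Assume that $\mathscr{L}H$ is not exceptional. There are a constant $C_1$ and maps $g_r:\Quad\to L(B(1,3\lceil r^{2/3}\rceil))$, $r\in\mathbb{N}$, such that $g_r(0)=1$ and, for all $s,s'\in\Quad$,
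$$\frac{\|s-s'\|_1}{C_1}-o(1)\leq\frac{|g_r(s)^{-1}g_r(s')|}{r}\leq C_1\|s-s'\|_1+o(1)\qquad(r\to\infty).$$
\end{lemma}

\begin{proof}
For a wreath product with an infinite lamp group, fix a geodesic ray $\gamma$ issued from $1$ in the lamp group. Let $g_r(s_1,s_2)$ take the values $\gamma(\lfloor rs_1\rfloor)$ and $\gamma(\lfloor rs_2\rfloor)$ at $1$ and at one of its neighbours.

In the other cases, set $\rho=\lceil r^{2/3}\rceil$. We shall find elements $t_1,\dots,t_{2N}\in L(B(1,3\rho))$ with disjoint supports, and a number $w\leq\rho$ with $Nw/r\to\infty$, having the following property. For every union $\Gamma$ of two intervals of indices, any product $\prod_{i\in\Gamma}t_i^{\pm1}$ has length at least $w|\Gamma|$ and at most $O(w|\Gamma|+\rho)$. It then suffices to set
$$g_r(s_1,s_2)=\prod_{i\leq\min(N,\,rs_1/w)}t_i\ \prod_{i\leq\min(N,\,rs_2/w)}t_{N+i}.$$

For a lamplighter, $H$ is not virtually cyclic, so $|B(1,\rho)|\geq\rho^2/2$ by \cite{WD}. Enumerate this ball in the depth-first order of a geodesic spanning tree. Let $t_i$ be a letter carried by the $i$-th vertex, and take $w=1$ and $N=\lfloor|B(1,\rho)|/2\rfloor$. Together with the root, $k$ consecutive vertices span a subtree with at most $k+\rho$ edges, which gives the upper bound. The lower bound is clear.

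For the three other families, fix a geodesic $1=p_0,\dots,p_{3\rho}$. For $1\leq i\leq\rho$, let $t_i$ be the swap of $p_i$ and $p_{i+2\rho}$, and take $w=\rho$ and $N=\lfloor\rho/2\rfloor$. The upper bound holds because $|t_i|=O(\rho)$. For $\rho\leq t<2\rho$ and $D=B(1,t)$, the function $g\mapsto\dim\big((W_D+gW_D)/W_D\big)$ is subadditive on $L(H)$. It equals $|\Gamma|\dim V$ on our product. On a letter it is at most $\dim V$, and it vanishes unless the edge of the letter leaves $D$. Summing over $t$ gives the lower bound.
\end{proof}

\section{The Embedding Theorem}\label{s:embedding}

The following is a variant of the coarse separation of \cite{BGT}.

\begin{definition}
A family $\mathcal{A}$ of subsets of a geodesic space $Z$ \emph{separates} $Z$ if, for every $D\geq0$, there are $A\in\mathcal{A}$ and two points at distance $\geq D$ from $A$ such that every path between them meets $A$. The family is \emph{zero-dimensional} if, for every $k$, the $k$-coarsely connected subsets of its members have uniformly bounded diameters.
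\end{definition}

We give $L(H)$ the metric induced by $\mathscr{L}H$. Theorem~\ref{t:embedding} rests on the following observation.

\begin{lemma}\label{l:separate}
Let $\mathscr{L}H$ be a finitely generated halo product and $Z$ a geodesic space. Let $\rho=(\phi,q):Z\to\mathscr{L}H$ satisfy $d(\rho(z),\rho(z'))\leq\lambda d(z,z')+\lambda$. For $y\in H$, set $A_y=q^{-1}(B(y,2\lambda+r_0))$. Assume that, for every $y$, any two points at distance $\geq D$ from $A_y$ are joined by a path avoiding $A_y$. Then, with $R=\lambda D+3\lambda+r_0$,
\begin{equation}\label{eq:pseudo}
\supp(\phi(z)^{-1}\phi(z'))\subset\{q(z),q(z')\}^{+R}\quad\text{for all }z,z'\in Z.
\end{equation}
\end{lemma}

\begin{proof}
If $y$ is at distance $>R$ from $q(z)$ and $q(z')$, then $z$ and $z'$ are at distance $\geq D$ from $A_y$. Join them by a path avoiding $A_y$, and subdivide it so that consecutive points are at distance $\leq1$. By Fact~\ref{f:local}, the colourings of consecutive points agree at $y$.
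\end{proof}

We now recall the thick bigon property \cite[Definition~3.2]{GT24}. Two paths are \emph{$C$-homotopic} if they are related by finitely many moves, each replacing a subpath $\zeta$ with a path $\xi$ having the same endpoints and satisfying $\mathrm{diam}(\zeta\cup\xi)\leq C$. The property asks for a constant $C$ such that, for every $R$, there is $L$ as follows: any two points are joined by a path $\gamma$ such that, for each $p\in\gamma$ at distance $\geq L$ from both endpoints, some path $C$-homotopic to $\gamma$ avoids $B(p,R)$.

\begin{prop}\label{p:bigon}
A geodesic space with the thick bigon property is not separated by any zero-dimensional family.
\end{prop}

\begin{proof}
Let $C\geq1$ be as above and let $\mathcal{A}$ be zero-dimensional. Choose $R$ such that $R-2C-1$ bounds the diameters of the $4C$-coarse components of the members of $\mathcal{A}$, and let $L$ be the corresponding constant. Suppose that $A\in\mathcal{A}$ meets every path between two points $x,x'$ at distance $>L+C$ from $A$. Let $A_j$ be the $4C$-coarse components of $A$, and let $\chi$ be the indicator function of the path component of $x$ in $Z\setminus A$. For $d(v,w)\leq C$, set
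$$\omega_j(v,w)=\chi(w)-\chi(v)\ \text{ if }d(v,A_j)\leq C,\qquad\omega_j(v,w)=0\ \text{ otherwise}.$$
If $\chi$ is not constant on a set of diameter $\leq C$, then all the points of this set are within $C$ of $A$, hence of one and the same $A_j$. So, on any set of diameter $\leq C$, each $\omega_j$ is either zero or the coboundary of $\chi$. It follows that the sum $\iota_j(\gamma)$ of $\omega_j$ along a fine subdivision of a path $\gamma$ is well defined and invariant under $C$-homotopy.

Let $\gamma$ be the path from $x$ to $x'$ given by the thick bigon property. Since $\sum_j\iota_j(\gamma)=-1$, some $\iota_j(\gamma)$ is non-zero. Every path $C$-homotopic to $\gamma$ then meets $A_j^{+C}$. This set lies in $B(p,R)$ for any $p\in\gamma\cap A_j^{+C}$, a contradiction.
\end{proof}

\begin{ex}\label{e:strict}
Let $Z$ be made of two copies $P_1,P_2$ of the grid $\Z^2$ and, for each $n\geq1$, of an edge $e_n$ from $(n,0)\in P_1$ to $(2^n,0)\in P_2$.

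Given $C$, there is $n_0$ such that a loop of diameter $\leq C$ crosses $e_n$ algebraically zero times whenever $n\geq n_0$. The algebraic crossing numbers with each of these edges, and with $\bigcup_{n<n_0}e_n$, are thus invariant under $C$-homotopy. For a path from $P_1$ to $P_2$, one of them is non-zero. Choosing the endpoints far from all the $e_n$ shows that $Z$ does not have the thick bigon property.

Now let $\mathcal{A}$ be a zero-dimensional family in $Z$. Its traces on $P_1$ and $P_2$ are zero-dimensional in the grid, which has the thick bigon property \cite[Lemma~3.4]{GT24}. By Proposition~\ref{p:bigon}, there is $D$ such that the points of $P_i$ at distance $\geq D$ from any given $A\in\mathcal{A}$ are connected to each other in $P_i\setminus A$. The half-line $\{(n,0)\mid n\geq1\}\subset P_1$ cannot lie in a neighbourhood of $A$, so some $e_n$ is at distance $\geq D$ from $A$. Hence $\mathcal{A}$ does not separate $Z$.
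\end{ex}

\begin{proof}[Proof of Theorem~\ref{t:embedding}]
A coarse embedding of a geodesic space is coarsely Lipschitz. Let $\mathcal{A}$ be the family of the sets $A_y$ of Lemma~\ref{l:separate}, for all $y$ and all coarse embeddings with the given parameters. For $z\in A_y$, the point $\rho(z)$ is within $2\lambda+r_0$ of $(\phi(z),y)$, and the fibre over $y$ is isometric to $L(H)$. So the members of $\mathcal{A}$ embed uniformly coarsely into $L(H)$, and Lemma~\ref{l:separate} applies. Fixing $z$ in \eqref{eq:pseudo} gives the pseudo-leaf.

If $L(H)$ is locally finite, a $k$-coarsely connected subset of $L(H)$ lies in a coset of the finite group generated by the elements of length $\leq k$. So $\mathcal{A}$ is zero-dimensional. The last assertion follows from Proposition~\ref{p:bigon} and Example~\ref{e:strict}.
\end{proof}

\begin{remark}
An amalgam of two one-ended finitely presented groups over an infinite locally finite subgroup is separated by a neighbourhood of that subgroup, so it does not have the thick bigon property. Thus \cite[Proposition~3.6]{GT24}, on fleshy spaces, needs an additional connectedness assumption on the intersections of the pieces. We do not use that proposition.
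\end{remark}

We end this section by passing from pseudo-leaves to leaves.

\begin{lemma}\label{l:leaf}
Let $G$ be an infinite finitely generated group and $\mathscr{L}H$ a standard halo product. Let $\rho=(\phi,q):G\to\mathscr{L}H$ be a Lipschitz map satisfying \eqref{eq:pseudo}, such that $q$ is a quasi-isometric embedding. Then there is a colouring $c_0$ such that $\rho$ lies at finite distance from $z\mapsto(c_0,q(z))$. The distance is bounded in terms of the groups, $R$, and the parameters of $\rho$ and $q$.
\end{lemma}

\begin{proof}
Set $V_z=B(q(z),R)$, and call two points \emph{far} if their balls are disjoint. Any finite set of points admits a point far from all of them. If $z,z'$ are far, Lemma~\ref{l:split}, applied with the help of a third point, gives $\phi(z)^{-1}\phi(z')\in L(V_z)L(V_{z'})$. So the cosets $\phi(z)L(V_z)$ and $\phi(z')L(V_{z'})$ have a unique common element $c(z,z')$. For three pairwise far points, the three elements so obtained differ by colourings with disjoint supports and trivial product, so they are equal. Hence $c(z,z')$ is a constant $c_0$.

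It remains to bound the size of $\phi(z)^{-1}c_0\in L(V_z)$. Outside wreath products, this group is finite. In a wreath product, $\phi(z)^{-1}c_0$ is the restriction to $V_z$ of $\phi(z)^{-1}\phi(z')$ for any $z'$ far from $z$, and $z'$ can be chosen at bounded distance from $z$.
\end{proof}

\section{Quasi-isometric embeddings}\label{s:cones}

In this section, $X=\mathscr{M}H$ and $Y=\mathscr{N}K$ are standard, $X$ is not exceptional, and $\Phi=(\phi,q):X\to Y$ is a $\lambda$-Lipschitz map with $d(\Phi(x),\Phi(x'))\geq d(x,x')/\lambda-\lambda$.

\subsection{Asymptotic cones}

A \emph{cone} is specified by a non-principal ultrafilter $\omega$, basepoints $o_n\in X$ and integers $r_n\to\infty$. Statements about the terms of a sequence, including the symbols $o(\cdot)$ and $O(\cdot)$, are understood along $\omega$. For sequences in one of our groups, we set
$$d(z,z')=\lim_\omega d(z_n,z_n')/r_n\in[0,\infty]\quad\text{and}\quad\|z\|=\lim_\omega|z_n|/r_n.$$
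Let $\mathbf{X}$ and $\mathbf{Y}$ be the sets of sequences at finite distance from $(o_n)$ and $(\Phi(o_n))$. We do not identify sequences at distance zero, because we shall multiply them termwise. Let $\mathbf{K}$ be the usual asymptotic cone of $K$ based at $(q(o_n))$. We obtain a $\lambda$-biLipschitz map $\Phi:\mathbf{X}\to\mathbf{Y}$ and a $1$-Lipschitz map $\pi:\mathbf{Y}\to\mathbf{K}$. A point of $\pi^{-1}(y)$ is said to lie \emph{over} $y$.

Two sequences $z=(c,p)$ and $z'=(c',p')$ in $Y$ \emph{agree at} $y\in\mathbf{K}$ if $\supp(c_n^{-1}c_n')$ avoids $B(y_n,\eta r_n)$ for some $\eta>0$. This is an equivalence relation. They \emph{differ only at} $y^1,\dots,y^k$ if these supports lie in balls of radius $o(r_n)$ centred at $y^1_n,\dots,y^k_n$. Fact~\ref{f:local} has the following consequences.

\begin{fact}\label{f:cone}
Two points $z,z'\in\mathbf{Y}$ agree at every $y$ such that $d(y,\pi(z))>d(z,z')$. They differ only at $y^1,\dots,y^k$ if and only if they agree at every other point of $\mathbf{K}$. The points of a connected subset of $\mathbf{Y}$ that avoids $\pi^{-1}(y)$ pairwise agree at $y$.
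\end{fact}

For the last assertion, note that the equivalence classes are open in $\mathbf{Y}\setminus\pi^{-1}(y)$. We now restate Proposition~\ref{p:screen} in the cone, with $C_2=2C_0$.

\begin{lemma}\label{l:screen}
Let $z,z',w,w'$ be sequences in $Y$ and $y\in\mathbf{K}$. Assume that $z,z'$ lie over $y$ and differ only at $y$, and that $w,w'$ agree at $y$. Then
$$d(z,z')\leq C_2\big(d(z,w)+d(z',w')\big).$$
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite and, after translating, that the arrow of $z_n$ is $1$. Let $c,c',e,e'$ be the colourings of $z,z',w,w'$. Write $u=c^{-1}c'=avb$ with $a=c^{-1}e$, $v=e^{-1}e'$ and $b=e'^{-1}c'$. Then $\|a\|\leq2d(z,w)$, $\|b\|\leq2d(z',w')$ and $\|u\|=d(z,z')$. For $\eta>0$ small enough, Proposition~\ref{p:screen} applies to $u_n=a_nv_nb_n$ with the integer $\lceil\eta r_n\rceil$. The term involving $\tau$ is bounded, so it disappears after dividing by $r_n$.
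\end{proof}

\begin{lemma}\label{l:flat}
Let $Z\subset\mathbf{Y}$. Assume that, for every $y\in\mathbf{K}$, the points of $Z$ that are not over $y$ are dense in $Z$ and pairwise agree at $y$. Then $d(z,z')=d(\pi(z),\pi(z'))$ for all $z,z'\in Z$.
\end{lemma}

\begin{proof}
Any two points of $Z$ differ only at their projections. By density, we may assume that $z=(c,p)$ and $z'=(c',p')$ lie over distinct points $y$ and $y'$, and there is a point of $Z$ over neither of them. Lemma~\ref{l:split} then gives $c'=cuu'$, where $u_n$ and $u_n'$ are supported in balls of radius $o(r_n)$ centred at $p_n$ and $p_n'$.

Set $\hat z=(cu,p)$. Every $w\in Z$ that is not over $y$ agrees at $y$ with $z'$, hence with $\hat z$. Lemma~\ref{l:screen}, applied to $z,\hat z,w,\hat z$, yields $d(z,\hat z)\leq C_2d(z,w)$. By density, $d(z,\hat z)=0$. Symmetrically, $d(z',(cu,p'))=0$. Therefore $d(z,z')=d(y,y')$.
\end{proof}

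\subsection{Vertical and horizontal quadrants}

\begin{prop}\label{p:quadrant}
Let $f:\Quad\to\mathbf{Y}$ be a biLipschitz embedding. One of the following holds.
\begin{itemize}
\item The map $f$ is \emph{vertical}: $\pi f$ is constant, say equal to $y$, and the points $f(s)$ pairwise differ only at $y$.
\item The map $f$ is \emph{horizontal}: $\pi f$ is a biLipschitz embedding and, for every $y$, the points $f(s)$ that are not over $y$ pairwise agree at $y$.
\end{itemize}
\end{prop}

\begin{proof}
By Fact~\ref{f:cone}, if $\pi f$ equals $y$ on a connected set, then the images of the points of this set pairwise differ only at $y$. This settles the case where $\pi f$ is constant.

Assume that $\pi f$ is not constant. Fix $y\in\mathbf{K}$ and a component $U$ of the non-empty open set $\{\pi f\neq y\}$. The points of $f(U)$ pairwise agree at $y$. We claim that $U$ is dense.

If not, let $V$ be a component of $\Quad\setminus\overline{U}$. The closed sets $\overline{V}$ and $\Quad\setminus V$ are connected and cover $\Quad$. Since the quadrant is unicoherent, their intersection $\partial V$ is connected. Moreover $\partial V\subset\overline{U}\setminus U$, so $\pi f=y$ on $\partial V$. Hence, for $s,t\in\partial V$, the points $f(s)$ and $f(t)$ differ only at $y$. By Lemma~\ref{l:screen},
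$$d(f(s),f(t))\leq C_2\big(d(f(s),f(s'))+d(f(t),f(t'))\big)\quad\text{for all }s',t'\in U.$$
Letting $s'\to s$ and $t'\to t$ gives $s=t$. So $\partial V$ has at most one point, and yet it separates $V$ from $U$. This is impossible in a quadrant.

Thus $U$ is dense, and it is the only component of $\{\pi f\neq y\}$. As $y$ is arbitrary, Lemma~\ref{l:flat} applies to $f(\Quad)$ and shows that $f$ is horizontal.
\end{proof}

Let $g(s)$ denote the sequence $(g_{r_n}(s))$ provided by Lemma~\ref{l:quadrant} for $X$. For every $x\in\mathbf{X}$, the map
$$f_x:\Quad\to\mathbf{Y},\qquad f_x(s)=\Phi(x\,g(s))$$
is a $\lambda C_1$-biLipschitz embedding with $f_x(0)=\Phi(x)$. We call $x$ vertical or horizontal according to the type of $f_x$.

A sequence $h$ in $H$ is \emph{long} if $0<\|h\|<\infty$. A sequence $a$ in $M(H)$ is \emph{remote} if $\|a\|<\infty$ and $\supp(a_n)$ avoids $B(1,\eta r_n)$ for some $\eta>0$. We shall use three observations.
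\begin{itemize}
\item[(a)] A remote $a$ commutes with every $g(s)$, so $d(f_x(s),f_{xa}(s))\leq\lambda\|a\|$.
\item[(b)] If $h$ is long, then $hg(s)h^{-1}$ and $h^{-1}g(s)h$ are remote.
\item[(c)] For all $x,x'\in\mathbf{X}$, we have $x'=xhah'$ with $h,h'$ long and $a$ remote.
\end{itemize}
For (c), write $x^{-1}x'=ck$ with $c$ in $M(H)$ and $k$ in $H$. Take $h$ long with $\|h\|>\|ck\|$, and set $a=h^{-1}ch$ and $h'=h^{-1}k$.

\begin{lemma}\label{l:type}
If $x$ is vertical and $a$ is remote, then $q(xa)=q(x)$ in $\mathbf{K}$. If one point of $\mathbf{X}$ is vertical, then all of them are.
\end{lemma}

\begin{proof}
Let $x$ be vertical and $a$ remote, and set $y=q(x)$. Suppose that $xa$ is horizontal, or that it is vertical with $q(xa)\neq y$. In both cases there are $s,t$ arbitrarily far apart such that $f_{xa}(s)$ and $f_{xa}(t)$ agree at $y$. By (a) and Lemma~\ref{l:screen}, $d(f_x(s),f_x(t))\leq2C_2\lambda\|a\|$, a contradiction. So $xa$ is vertical and $q(xa)=q(x)$.

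Now let $h$ be long. The point $xhg(s)$ is at distance $\|h\|$ from $x\cdot hg(s)h^{-1}$, whose image under $q$ is $y$ by (b) and the previous paragraph. So $\pi f_{xh}$ is bounded, and $xh$ is vertical. We conclude by (c).
\end{proof}

Accordingly, we say that the cone itself is vertical or horizontal.

\begin{prop}\label{p:horizontal}
In a horizontal cone, for all $x,x'\in\mathbf{X}$, the points $\Phi(x)$ and $\Phi(x')$ differ only at $q(x),q(x')$, and $d(\Phi(x),\Phi(x'))=d(q(x),q(x'))$.
\end{prop}

\begin{proof}
Fix $y\in\mathbf{K}$. For $x\in\mathbf{X}$, let $\chi(x)$ be the class, for agreement at $y$, of the points $f_x(s)$ that are not over $y$. If $q(x)\neq y$, this is the class of $\Phi(x)$. We show that $\chi$ is constant.

Let $a$ be remote, and choose $s$ with $d(\pi f_x(s),y)>\lambda\|a\|$. By (a) and Fact~\ref{f:cone}, $f_{xa}(s)$ is not over $y$ and agrees with $f_x(s)$ at $y$. So $\chi(xa)=\chi(x)$.

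Let $h$ be long, and choose $s$ with $d(\pi f_x(s),y)>\lambda\|h\|$. Then $\Phi(xg(s)h)$ is not over $y$ and agrees with $f_x(s)$ at $y$, so $\chi(xg(s)h)=\chi(x)$. But $xg(s)h=xh\cdot h^{-1}g(s)h$, so $\chi(xg(s)h)=\chi(xh)$ by (b) and the previous paragraph. Hence $\chi(xh)=\chi(x)$.

By (c), $\chi$ is constant, which proves the first assertion. Each quadrant has at most one point over $y$, so Lemma~\ref{l:flat} applies to $\Phi(\mathbf{X})$ and gives the second assertion.
\end{proof}

\begin{prop}\label{p:vertical}
In a vertical cone, $q(xa)=q(x)$ for every $x\in\mathbf{X}$ and every sequence $a$ in $M(H)$ with $\|a\|<\infty$.
\end{prop}

\begin{proof}
Set $\ell=\|a\|$, and let $(c_t,p_t)$ be a geodesic from $x_n$ to $x_na_n$. We measure lengths in units of $r_n$ and ignore errors $o(1)$. Fix an integer $k\geq1$ and set $\eta=1/k^2$. On a geodesic of $H$ issued from $p_0$, take $k$ points spaced $5\eta$ apart. The balls of radius $2\eta$ around them are disjoint. So one of these points, say $p$, satisfies $d(p,p_0)\leq5/k$ and is such that the arrow $p_t$ spends a time at most $\ell/k$ in $B(p,2\eta)$.

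An \emph{excursion} starts when the arrow is in $B(p,\eta)$ and ends when it next leaves $B(p,2\eta)$. Every excursion but the last takes a time at least $\eta$, so there are at most $1+\ell/(k\eta)$ of them. In particular their number is bounded, hence independent of $n$.

Let us follow the point $(c_t,p)$. Between two consecutive excursions, as well as before the first and after the last, it is multiplied by a remote element. So its image under $q$ does not move, by Lemma~\ref{l:type}. During an excursion of duration $\delta$, it moves by at most $\delta+4\eta$. Taking into account the two trips between $p_0$ and $p$,
$$d(q(x),q(xa))\leq\lambda\left(\frac{10}{k}+\frac{\ell}{k}+4\eta\Big(1+\frac{\ell}{k\eta}\Big)\right).$$
The right-hand side tends to $0$ as $k\to\infty$.
\end{proof}

\subsection{Proof of the alternative}

\begin{proof}[Proof of Theorem~\ref{t:alternative}]
We first show that all the cones have the same type. For $x\in X$ and $r\geq1$, set
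$$\theta(x,r)=d\big(q(x),q(xg_r(1,0))\big)/r\quad\text{and}\quad\theta_0=1/(\lambda C_1).$$
Consider a cone given by $(o_n,r_n)$, and sequences with $d(o_n,o_n')\leq1$ and $|r_n-r_n'|\leq1$. By Propositions~\ref{p:horizontal} and~\ref{p:vertical}, $\lim_\omega\theta(o_n',r_n')$ is $0$ if the cone is vertical, and is at least $\theta_0$ if it is horizontal. Arguing by contradiction, we find $r_*$ such that the truth of the inequality $\theta(x,r)<\theta_0/2$ is the same for any two neighbouring pairs $(x,r),(x',r')$ with $r,r'\geq r_*$. Since $X$ is connected, it is the same for all pairs with $r\geq r_*$. Our claim follows.

Assume that all the cones are vertical. If (ii) failed, there would be $\epsilon>0$, $x_n\in X$ and $a_n\in M(H)$ with $d(q(x_n),q(x_na_n))>\epsilon|a_n|+n$. The cone based at $x_n$ with $r_n=|a_n|$ would contradict Proposition~\ref{p:vertical}.

Assume that all the cones are horizontal. The same reasoning with Proposition~\ref{p:horizontal} shows that $q$ is a quasi-isometric embedding. By Lemma~\ref{l:leaf}, it remains to check \eqref{eq:pseudo}. If it fails for every $R$, we find $x_n,x_n'$ whose colourings $\phi(x_n),\phi(x_n')$ disagree at a point $y_n$ lying at distance $>n$ from $q(x_n)$ and $q(x_n')$. Join $x_n$ to $x_n'$ by a path, and replace them with the first and the last points of this path in $q^{-1}(B(y_n,n))$. For large $n$, Fact~\ref{f:local} shows that these points exist and that their colourings still disagree at $y_n$. Their images under $q$ are at distance between $n-\lambda$ and $n$ from $y_n$, so $d(x_n,x_n')=O(n)$. The cone based at $x_n$ with $r_n=n$ contradicts Proposition~\ref{p:horizontal}.
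\end{proof}

\section{Rigidity of quasi-isometries}\label{s:rigidity}

We now prove Theorem~\ref{t:rigidity}. Let $\Phi=(\phi,q):X\to Y$ be a quasi-isometry between $X=\mathscr{M}H$ and $Y=\mathscr{N}K$, and let $\Psi$ be a quasi-inverse. We take $\lambda$ large enough for both maps.

A biLipschitz bijection between bases induces an aptolic biLipschitz bijection between the corresponding standard halo products. So a two-ended base can always be replaced with $\Z$. If $X$ and $Y$ are both exceptional, they are then quasi-isometric to Diestel--Leader graphs, with $\pi$ as the height function. Eskin, Fisher and Whyte \cite{EFW2} proved that a quasi-isometry between such graphs sends level sets of the height to level sets, up to a uniformly bounded distance, and so does its quasi-inverse. This is our statement in that case.

Assume from now on that one of the two groups, say $X$, is not exceptional. No leaf is quasi-dense in $Y$, so all the cones of $\Phi$ are vertical. It follows that $Y$ is not exceptional either. Indeed, in an exceptional group, balls of radius $o(r_n)$ contain $o(r_n)$ lamps, so the points of a vertical quadrant would be at distance zero from each other. Hence Theorem~\ref{t:alternative}(ii) holds for both $\Phi$ and $\Psi$.

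\subsection{Maps between the bases}

For $c\in M(H)$, define $\beta_c:H\to K$ by $\beta_c(p)=q(c,p)$. The maps $\bar\beta_e:K\to H$, $e\in N(K)$, are defined in the same way from $\Psi$.

\begin{lemma}\label{l:beta}
The maps $\beta_c$ are quasi-isometries with uniform parameters. For all $c,c'$, we have $d(\beta_c(p),\beta_{c'}(p))=o(|p|)$ as $|p|\to\infty$.
\end{lemma}

\begin{proof}
By moving one of the arrows, we deduce from Theorem~\ref{t:alternative}(ii) that for every $\epsilon>0$ there is $D$ such that
\begin{equation}\label{eq:sub}
d(q(x),q(x'))\leq\lambda\,d(\pi(x),\pi(x'))+\epsilon\,d(x,x')+D\quad\text{for all }x,x'\in X.
\end{equation}
The same holds for $\Psi$. The second assertion follows, since $d((c,p),(c',p))\leq2|p|+|c^{-1}c'|$.

Take $\epsilon=1/(4\lambda)$. The map $\beta_c$ is $\lambda$-Lipschitz. Applying \eqref{eq:sub} for $\Psi$ to $\Phi(c,p)$ and $\Phi(c,p')$ gives
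$$d(p,p')\leq\lambda\,d(\beta_c(p),\beta_c(p'))+d(p,p')/4+O(1),$$
so $\beta_c$ is a quasi-isometric embedding. Given $y\in K$, let $p$ minimise $\delta=d(\beta_c(p),y)$, and set $(c',p')=\Psi(\phi(c,p),y)$. This point is within $\lambda\delta+O(1)$ of $(c,p)$, hence within $2\lambda\delta+O(1)$ of $(c,p')$. Its image under $q$ is within $O(1)$ of $y$. By \eqref{eq:sub}, $\delta\leq d(\beta_c(p'),y)\leq\delta/2+O(1)$. So $\delta$ is uniformly bounded.
\end{proof}

In particular, $H$ and $K$ are quasi-isometric. We have to show that the $\beta_c$ are at uniformly bounded distance from each other, and the argument depends on the number of ends of $H$.

\subsection{One-ended bases}\label{s:one}

Consider the maps $p\mapsto\Phi(c,p)$. By Lemma~\ref{l:beta}, the associated sets $A_y$ are uniformly bounded. Since $H$ is one-ended, Lemmas~\ref{l:separate} and~\ref{l:leaf} apply with constants independent of $c$. So there is a map $\alpha:M(H)\to N(K)$ such that $\Phi(c,p)$ is uniformly close to $(\alpha(c),\beta_c(p))$. The same holds for $\Psi$. No leaf lies in a neighbourhood of another one, so $\alpha$ is a bijection.

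For a letter $t$, set $\delta(c,t)=\alpha(c)^{-1}\alpha(ct)\neq1$. There is a constant $R_1$ such that, if $t$ is applied with the arrow at $p$, then
\begin{equation}\label{eq:delta}
\supp\delta(c,t)\subset B(\beta_c(p),R_1)\cap B(\beta_{ct}(p),R_1).
\end{equation}
Choose $R_2\geq2$ such that $d(p,p')>R_2$ implies $d(\beta_c(p),\beta_c(p'))>2R_1$ for every $c$. Let $D_p$ be the union of $B(p,R_2)$ and of the finite components of its complement. Then $D_p=pD_1$ is finite and $H\setminus D_p$ is connected.

\begin{claim}\label{c:square}
If $a\in M(H\setminus D_p)$, then $d(\beta_c(p),\beta_{ca}(p))\leq2R_1$ for every $c$.
\end{claim}

Fix a letter $u$ applied at $p$. By \eqref{eq:delta}, it suffices to show that $\delta(ca,u)=\delta(c,u)$. We may therefore assume that $a$ is a single letter carried by $H\setminus D_p$. Since $a$ and $u$ commute,
$$\delta(c,u)\,\delta(cu,a)=\delta(c,a)\,\delta(ca,u).$$
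The four factors correspond to the sides of the square with vertices $c,cu,cua,ca$. Each side labelled by $u$ shares a vertex with each side labelled by $a$. By \eqref{eq:delta} and the choice of $R_2$, the two corresponding factors have disjoint supports. So $\delta(c,u)\delta(ca,u)^{-1}=\delta(cu,a)^{-1}\delta(c,a)$, and this element has empty support. The claim is proved.

Now let $a\in M(H)$ be arbitrary. Choose $J\subset H\setminus D_p$ with $|J|=2|D_p|$, and $p'$ with $D_{p'}\cap(D_p\cup J)=\emptyset$, both at uniformly bounded distance from $p$. Lemma~\ref{l:compress}, applied with $\Omega=H$, $O=H\setminus D_p$ and $P=D_p$, gives $a=a_1a_2a_3$ with $a_1,a_3\in M(H\setminus D_p)$ and $a_2\in M(D_p\cup J)$. Apply Claim~\ref{c:square} at $p$ for $a_1$ and $a_3$, and at $p'$ for $a_2$. We get
$$d(\beta_c(p),\beta_{ca}(p))\leq6R_1+2\lambda\,d(p,p').$$
Thus $\Phi$ lies at finite distance from the aptolic map $(c,p)\mapsto(\alpha(c),\beta_1(p))$.

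\subsection{Bases with infinitely many ends}

By Lemma~\ref{l:beta}, geodesics from $\beta_c(p)$ to $\beta_1(p)$ leave every ball as $|p|\to\infty$. So all the $\beta_c$ induce the same map on ends. There is $R_0$ such that every ball $B(p,R_0)$ separates three ends of $H$ from each other. Hence, for a uniform constant $R$, each of the balls $B(\beta_c(p),R)$ and $B(\beta_1(p),R)$ separates the same three ends of $K$ from each other.

These two balls must meet. Otherwise the second lies in a single component of the complement of the first. Two of the three ends then lie in other components, and they are joined through the first ball without meeting the second. Therefore $d(\beta_c(p),\beta_1(p))\leq2R$.

\subsection{Two-ended bases}

Assume that $H=K=\Z$. By Lemma~\ref{l:beta}, the $\beta_c$ all have the same orientation. After a reflection, and after enlarging $\lambda$, we may assume that
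\begin{equation}\label{eq:mono}
\beta_c(p')\leq\beta_c(p)-(p-p')/\lambda+\lambda\quad\text{for all }c\text{ and all }p'\leq p,
\end{equation}
and similarly for the $\bar\beta_e$. Set $\epsilon=1/(4\lambda)$.

\begin{claim}\label{c:marker}
For every large integer $R$, there is $u\in M([-\epsilon R,\epsilon R])$ such that, for every $x\in X$:
\begin{itemize}
\item[(1)] $q(xu)$ and $\supp(\phi(x)^{-1}\phi(xu))$ lie in $B(q(x),\epsilon R)$;
\item[(2)] for $h=\pm R\in H$, the colourings $\phi(xh)$ and $\phi(xuh)$ disagree at some point of $B(q(x),\epsilon R)$.
\end{itemize}
\end{claim}

Take $u=g_R(s)$, where $s$ is fixed and $\|s\|_1>2\lambda^2C_1C_2$. A sequence of counterexamples with $R\to\infty$ defines a cone, which is vertical. So (1) holds along the ultrafilter. If (2) failed, then $\Phi(xh)$ and $\Phi(xuh)$ would agree at $q(x)$. Lemma~\ref{l:screen} would give $d(f_x(0),f_x(s))\leq2\lambda C_2$, contradicting the choice of $s$. This proves the claim. We fix such an $R$, with $\epsilon R>\lambda$.

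\begin{claim}\label{c:side}
If $a$ is supported in $(-\infty,p-R]$ or in $[p+R,\infty)$, then $|\beta_{ca}(p)-\beta_c(p)|\leq2\epsilon R+2\lambda$ for every $c$.
\end{claim}

By symmetry, we treat the first case. Write $a$ as a product of letters carried by $I=(-\infty,p-R]$, and let $\mathcal{C}$ be the finite set of colourings met on the way from $c$ to $ca$. Choose $c^*\in\mathcal{C}$ maximising $y=\beta_{c^*}(p)$. Let $u_p$ be the translate of $u$ by $p$; it commutes with $M(I)$. By (2), the colourings $\phi(c^*,p-R)$ and $\phi(c^*u_p,p-R)$ disagree at some point $y^*\geq y-\epsilon R$.

Let $e\in\mathcal{C}$. Move from $(c^*,p-R)$ to $(e,p-R)$ inside $\mathcal{C}\times I$, and in parallel from $(c^*u_p,p-R)$ to $(eu_p,p-R)$. By (1), \eqref{eq:mono} and the choice of $c^*$, along both paths we have
$$q\leq y+\epsilon R-R/\lambda+\lambda<y^*-\lambda.$$
So the disagreement at $y^*$ persists. Next, move both arrows from $p-R$ to $p$. Along these paths $q\leq\beta_e(p)+\epsilon R+\lambda$, and at the end, by (1), there is no disagreement above $\beta_e(p)+\epsilon R$. Hence $y^*\leq\beta_e(p)+\epsilon R+2\lambda$. So every $\beta_e(p)$, $e\in\mathcal{C}$, lies in $[y-2\epsilon R-2\lambda,\,y]$, which proves the claim.

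If $X$ is a wreath product, write an arbitrary $a$ as a product of two elements supported in $(-\infty,p]$ and $(p,\infty)$. Claim~\ref{c:side}, applied at $p+R$ and at $p-R$, concludes the proof. If $Y$ is a wreath product, the same argument shows that $\Psi$ has the required form, and then so does $\Phi$.

In the remaining case, we count. Set $v_M(\ell)=|M([0,\ell])|$ and $v_N(\ell)=|N([0,\ell])|$. These numbers at least double when $\ell$ increases by one. Let $p<p'$ and $S=[p,p']$. By Claim~\ref{c:side} applied at $p-R$ and $p'+R$, for every $e\in cM(S)$ we have $\beta_e(p)=\beta_c(p)+O(1)$ and $\beta_e(p')=\beta_c(p')+O(1)$. By \eqref{eq:mono}, $q$ sends the connected set $cM(S)\times S$ into a bounded neighbourhood of $[\beta_c(p),\beta_c(p')]$. Since the preimages of points under $\Phi$ have bounded size, we obtain
\begin{equation}\label{eq:count}
v_M(p'-p)\leq v_N\big(\beta_c(p')-\beta_c(p)+O(1)\big).
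\end{equation}
Now set $e=\phi(c,p)$, $y=\beta_c(p)$ and $y'=\beta_c(p')$. Then $\bar\beta_e(y)=p+O(1)$. The element $e^{-1}\phi(c,p')$ is supported below $y'+O(1)$, so Claim~\ref{c:side} for $\Psi$ gives $\bar\beta_e(y')=p'+O(1)$. Apply \eqref{eq:count} for $\Psi$ to $e$ and $[y,y'-D]$, where $D$ is a large constant. For $p'-p$ large, we get
$$v_N\big(\beta_c(p')-\beta_c(p)-D\big)\leq v_M(p'-p).$$
Together with \eqref{eq:count}, this shows that $\beta_c(p')-\beta_c(p)$ is independent of $c$ up to a uniform error. Given $c$ and $p$, take $p'$ far to the right of $p$ and of $\supp(c)$. Then $\beta_c(p')=\beta_1(p')+O(1)$ by Claim~\ref{c:side}, hence $\beta_c(p)=\beta_1(p)+O(1)$. This completes the proof of Theorem~\ref{t:rigidity}. \qed

\section{Classification}\label{s:class}

By Theorem~\ref{t:rigidity}, a quasi-isometry $\mathscr{M}H\to\mathscr{N}K$ between standard halo products can be taken of the form $(c,p)\mapsto(\phi(c,p),\beta(p))$. We keep this notation throughout the section. There is then a constant $R$ such that a step taken with the arrow at $p$ changes $\phi$ only in $B(\beta(p),R)$.

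\subsection{Comparing the lamps}

\begin{lemma}\label{l:block}
Let $S\subset H$ be finite and connected, with $|S|\geq2$. Then $M(S)$ embeds quasi-isometrically into $N(\beta(S)^{+R})$, by a map whose point preimages have size bounded independently of $S$.
\end{lemma}

\begin{proof}
Fix $p\in S$ and take $c\mapsto\phi(1,p)^{-1}\phi(c,p)$. Its image lies in $N(\beta(S)^{+R})$ because $M(S)\times S$ is connected.
\end{proof}

Corollary~\ref{c:wreath} follows from Theorem~\ref{t:rigidity} and this lemma. Moreover, $\log|M(S)|$ has order $|S|$ for lamplighters, $|S|\log|S|$ for lampjugglers, and $|S|^2$ for lampcloners. So groups from two different families among these three are never quasi-isometric, whatever their infinite bases.

\begin{proof}[Proof of Theorem~\ref{t:scaling}]
Assume that one of the two pairs of groups is quasi-isometric. Compare factorials, or degrees of growth, in Lemma~\ref{l:block}. For every finite connected $S$, we get
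$$m|S|\leq n|\beta(S)^{+R}|+O(1).$$
The symmetric inequality holds for a quasi-inverse $\bar\beta$.

Let $T\subset K$ be finite and non-empty. The $2$-coarse components of $T$ have disjoint boundaries, so we may assume that $T^{+1}$ is connected. For suitable constants $R'$ and $R''$, the set $S=\bar\beta(T)^{+R'}$ is connected, contains $\beta^{-1}(T)$, and satisfies $\beta(S)^{+R}\subset T^{+R''}$. Moreover $\bar\beta(T^{+1})^{+R}\subset\beta^{-1}(T^{+R''})$. Since $|T^{+R''}\setminus T|=O(|\partial T|)$, our two inequalities give
$$m|\beta^{-1}(T)|\leq n|T|+O(|\partial T|)\quad\text{and}\quad n|T|\leq m|\beta^{-1}(T)|+O(|\partial T|).$$
So $\beta$ is quasi-$(n/m)$-to-one.

The converse is known \cite{GT24,Dum25}. By \cite[Proposition~4.2]{GT22}, a quasi-$(n/m)$-to-one quasi-isometry $\beta$ is induced, up to finite distance, by a bijection $H\times\{1,\dots,m\}\to K\times\{1,\dots,n\}$. In both cases this bijection induces an isomorphism $\alpha:M(H)\to N(K)$. The maps $(\alpha,\beta)$ and $(\alpha^{-1},\bar\beta)$ are Lipschitz and are quasi-inverse to each other.
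\end{proof}

\subsection{Lamplighter groups}

Over a base with infinitely many ends, quasi-isometries need not be aptolic, so the divisibility argument of \cite{GT21} does not apply directly. We replace the missing bijection between colourings with a map of constant multiplicity. The idea of looking for a region where a multiplicity is exactly constant is akin to Cooper's argument in the appendix of \cite{FM}.

\begin{prop}\label{p:primes}
Let $E,F$ be non-trivial finite groups and $H,K$ finitely generated groups with infinitely many ends. If $E\wr H$ and $F\wr K$ are quasi-isometric, then every prime dividing $|E|$ divides $|F|$.
\end{prop}

\begin{proof}
Enlarge $R$ so that $\beta(H)^{+R}=K$ and so that, for every $p$, the map $\phi(\cdot,p)$ is at most $R$-to-one and its image meets every coset of $N(B(\beta(p),R))$.

A \emph{branch} of a non-empty finite connected set $S\subset H$ is a component $P$ of $H\setminus S$. Set
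$$P'=K\setminus\beta(H\setminus P)^{+R}.$$
Since $H\setminus P$ is connected, for $p\notin P$ the restriction of $\phi(c,p)$ to $P'$ depends only on the restriction of $c$ to $P$. This defines a map $f_P:M(P)\to N(P')$. Set $\mu_P(b)=|f_P^{-1}(b)|$.

Let $P_1,\dots,P_k$ be all the branches of $S$. If $y\in P_j'$ is within $R$ of $\beta(p)$, then $p\in P_j$; so the $P_j'$ are pairwise disjoint. Their complement $T$ lies in a uniform neighbourhood of $\beta(S)$, and it contains $B(\beta(p),R)$ for every $p\in S$. Fix $p\in S$ and $b_j\in N(P_j')$. The colourings of $K$ that restrict to $b_j$ on each $P_j'$ form a coset of $N(T)$. Its preimage under $\phi(\cdot,p)$ has exactly $|E|^{|S|}\prod_j\mu_{P_j}(b_j)$ elements. Therefore
\begin{equation}\label{eq:mult}
\frac1C\leq\frac{|E|^{|S|}}{|F|^{|T|}}\prod_{j=1}^k\mu_{P_j}(b_j)\leq C,
\end{equation}
where $C$ depends neither on $S$ nor on the $b_j$. In particular each $\mu_{P_j}$ is positive and bounded, and
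\begin{equation}\label{eq:osc}
\prod_{j=1}^k\frac{\max\mu_{P_j}}{\min\mu_{P_j}}\leq C^2.
\end{equation}

Fix $R_0$ such that every ball of radius $R_0$ has at least three infinite branches. By \eqref{eq:mult}, there is $C'$ such that $\mu_P\leq C'$ for every branch $P$ of such a ball. We construct a sequence of these balls $B_i$, each with two distinguished infinite branches $Q_i$ and $Q_i^+$. Choose $B_1,Q_1,Q_1^+$ arbitrarily, and then choose $B_{i+1}\subset Q_i^+$. The connected set $H\setminus Q_i^+$ lies in a single branch of $B_{i+1}$, so two other infinite branches lie in $Q_i^+$; call them $Q_{i+1}$ and $Q_{i+1}^+$.

The $Q_i$ are pairwise disjoint and avoid all the $B_j$. For every $l$, the complement of $Q_1\cup\dots\cup Q_l$ is connected, because a path crossing $Q_i$ can be rerouted through $B_i$. Choose a finite connected subset $S$ of this complement containing $B_1,\dots,B_l$. Then $Q_1,\dots,Q_l$ are branches of $S$. Each $Q_i$ for which $\mu_{Q_i}$ is not constant contributes a factor at least $1+1/C'$ to \eqref{eq:osc}. Taking $l$ large, we find an infinite branch $P$ such that $f_P$ is exactly $\mu$-to-one for some integer $\mu\geq1$.

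Finally, let $U\subset P$ be finite. Choose a finite connected set $\hat U$ containing $U$ and a point $p\notin P$, and set $U'=P'\cap\beta(\hat U)^{+R}$. Changing $c$ on $U$ changes $f_P(c)$ only on $U'$. So $f_P^{-1}(N(U'))$ is a union of cosets of $M(U)$, and $|E|^{|U|}$ divides $\mu|F|^{|U'|}$. As $|U|$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lamplighters}]
We use two known results. First, for arbitrary infinite finitely generated $H$ and $K$, there is an \emph{aptolic} quasi-isometry $E\wr H\to F\wr K$ if and only if the conditions of the theorem hold \cite[Section~3]{GT21}. In particular, these conditions are sufficient. Second, if $E\wr\Z$ and $F\wr\Z$ are quasi-isometric, then $|E|$ and $|F|$ are powers of a common number \cite{EFW1,EFW2}.

Assume that $E\wr H$ and $F\wr K$ are quasi-isometric. By Theorem~\ref{t:rigidity}, so are $H$ and $K$. If they are one-ended, the same theorem provides an aptolic quasi-isometry, and the first result applies. If they are two-ended, they are biLipschitz equivalent to $\Z$, which has quasi-$\kappa$-to-one quasi-isometries for every $\kappa>0$, and the second result concludes. If they have infinitely many ends, they are not amenable, and we apply Proposition~\ref{p:primes} in both directions.
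\end{proof}

\section{Concluding remarks}\label{s:final}

\paragraph{Other halos.} Theorem~\ref{t:rigidity} does not extend to all halo products, even with $L(H)$ locally finite.

\begin{ex}\label{e:iterated}
Let $E,F$ be non-trivial finite groups. For $S\subset\Z$, set $E_S=\bigoplus_SE$. This group acts by left multiplication on the subset $E_S\times S$ of $E\wr\Z$. The groups
$$L(S)=\Big(\bigoplus_{E_S\times S}F\Big)\rtimes E_S$$
form a halo over $\Z$, with $L(\Z)$ locally finite, whose halo product is $F\wr(E\wr\Z)$. So the same group is a halo product over $\Z$ and over $E\wr\Z$, and these two bases are not quasi-isometric.
\end{ex}

\paragraph{Open questions.} In this example, colourings with distant supports need not commute. Our proofs use commutation, but also Proposition~\ref{p:screen}, which we have verified only for the standard families.

\begin{question}
Does Theorem~\ref{t:rigidity} hold for all finitely generated halo products, over infinite bases and with $L(H)$ non-trivial, in which colourings with distant supports commute?
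\end{question}

Theorem~\ref{t:alternative} relies on asymptotic cones, so it says nothing about coarse embeddings that distort distances. We also do not know whether the error in its second case can be bounded when $\Phi$ is not a quasi-isometry. Finally, over one-ended bases, Theorem~\ref{t:rigidity} reduces the classification of lampcloners and lampdesigners to the study of aptolic quasi-isometries, but the questions about them raised in \cite[Section~9]{GT24} are not settled here.

\end{document}
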